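\documentclass[11pt, a4paper]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{Definitions1}{Definition}[section]
\newtheorem{Theorems1}{Theorem}[section]
\newtheorem{Coroll1}[Theorems1]{Corollary}
\newtheorem{Lemma1}[Theorems1]{Lemma}
\newtheorem{Quest1}{Question}[section]

\newenvironment{proof}[1][Proof]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\hfill$\Box$\end{trivlist}}

\newcommand{\NF}{\mathrm{NF}}
\newcommand{\NFU}{\mathrm{NFU}}
\newcommand{\NFUm}{\mathrm{NFU}^{-\mathrm{AC}}}
\newcommand{\SF}{\mathrm{SF}^{+}}
\newcommand{\Ax}{\mathrm{AxCount}}
\newcommand{\CS}{\mathrm{CS}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Con}{\mathrm{Con}}
\newcommand{\nd}{\mathrm{nd}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\code}{\mathrm{code}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\eps}{\mathrel{\varepsilon}}
\newcommand{\mem}{\mathrel{\mu}}

\begin{document}
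\title{An interpretation of $\NF$ in $\NFU$ and the strength of extensions of $\NF$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an interpretation of Quine's `New Foundations' ($\NF$) in Jensen's theory $\NFU$ with infinity. The interpretation preserves the ground model: every model of $\NFU$ is, up to isomorphism, a set $X$ with $\mathcal{P}(X) \subseteq X$ in a model of $\NF$, and every Cantorian set of that model is equinumerous with a subset of $X$. This allows results about extensions of $\NFU$ to be transferred to $\NF$. We show that $\NF$ with the axiom `every Cantorian set is strongly Cantorian' is equiconsistent with $\mathrm{ZFC}$ plus the scheme of $n$-Mahlo cardinals, and that $\Ax$, $\Ax_\leq$ and $\Ax_\geq$ have strictly decreasing consistency strengths over $\NF$. We also show that $\NF$ refutes both the Axiom of Choice for well-ordered families and the Partition Principle.
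\end{abstract}

\section{Introduction}

When Ronald Jensen introduced $\NFU$ in \cite{jen69} he described it as a `slight (?)' modification of Quine's `New Foundations' ($\NF$) \cite{qui37}. The only change is that objects without members need not be equal, but the two theories have had very different histories. Models of $\NFU$ are easily obtained from models of ordinary set theory with an automorphism \cite{jen69, bof88}, and this has made it possible to measure the strength of many extensions of $\NFU$ \cite{hol01, sol97, ena04, mck15, mck16}. The theory $\NF$ refutes the Axiom of Choice \cite{spe53}, and for decades only lower bounds on the strength of its extensions were available \cite{ore64, hin75}. Holmes and Wilshaw \cite{hw} have now proved that $\NF$ is consistent, and they point out that their models can be made to satisfy the usual strong axioms. Their construction, however, needs a strong limit cardinal of uncountable cofinality in a well-founded universe. It does not turn a model of $\NFU$ into a model of $\NF$, and so it does not show that what has been learnt about $\NFU$ applies to $\NF$.

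We follow \cite{mck15, mck16} in writing $\NFU$ for Jensen's theory with a type-level pair (which yields Infinity) and Choice, and $\NFUm$ for the same theory without Choice. There is an obvious way of finding models of $\NFUm$ inside a model of $\NF$. Call $X$ a fat set if $\mathcal{P}(X) \subseteq X$ and $X \times X$ injects into $X$. A fat set becomes a model of $\NFUm$ once the members of $X \setminus \mathcal{P}(X)$ are regarded as urelements. This suggests a precise form of the question mark in Jensen's title.

\begin{Quest1} \label{Q:Main}
Which models of $\NFUm$ are fat sets in models of $\NF$? Do the axioms that have been studied over $\NFU$ have the same strength over $\NF$?
\end{Quest1}

We show that \emph{every} model of $\NFUm$ is a fat set in a model of $\NF$, and that this model of $\NF$ can be defined inside the given model (Theorem \ref{Th:Main}). In particular $\NFUm$ interprets $\NF$. Moreover, every Cantorian set of the new universe is equinumerous with a subset of the old one (Theorem \ref{Th:Cantorian}). It follows that $\NF$ and $\NFUm$ prove the same sentences, stratified or not, about the well-founded sets and about arithmetic with the $T$ operation. It also follows that Rosser's Axiom of Counting, Forster's two weakenings of it, and the Axiom of Cantorian Sets each have the same strength over $\NF$ as over $\NFU$. Thus Solovay's characterisation of the last of these by $n$-Mahlo cardinals holds for $\NF$ (Theorem \ref{Th:Equiconsistency}), and so does McKenzie's separation \cite{mck15} of the three counting axioms (Theorem \ref{Th:Separation}). The corresponding problem for $\NF$ is pointed out in \cite{mck16}.

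Our construction does not use the results of \cite{hw}, but it owes several ideas to that paper and to Holmes's tangled type theory \cite{hol95}. A type is placed above many candidates for its predecessor at once, the sets are those with a small support in a symmetric structure, and power sets are matched using the Schr\"{o}der--Bernstein Theorem. Two ingredients replace the transfinite recursion of \cite{hw}. The first is a tree, available in $\NFUm$, that has a copy of every tree, and hence of itself, as a subtree. The second is a generic graph in the style of Rado \cite{rad64}, which takes over the role of the near-litters of \cite{hw} and allows supports to be finite.

Section \ref{Sec:Generic} builds this graph. Section \ref{Sec:Comprehension} extracts from it a model of stratified comprehension, and Section \ref{Sec:NF} makes this model extensional. Section \ref{Sec:Cantorian} analyses the Cantorian sets, and Section \ref{Sec:Strength} contains the applications. In Section \ref{Sec:Choice}, which can be read independently, we show that one feature of the construction is unavoidable: $\NF$ proves that the universe has a well-orderable partition with too many pieces to admit a choice function.

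\section{Background} \label{Sec:Background}

The language of $\NFUm$ consists of $\in$, a predicate $\mathcal{S}$ for sethood and a binary function symbol $\langle \cdot, \cdot \rangle$. A formula is stratified if its terms can be given types so that the two sides of an equation have the same type, the right side of $\in$ is one type above the left, and a pair has the type of its components. The axioms say that only sets have members, that sets with the same members are equal, that $\langle \cdot, \cdot \rangle$ is injective, and that every stratified formula defines a set. The theory $\NF$ has full extensionality and stratified comprehension in the language $\{\in\}$. By \cite{qui45} and \cite{spe53} it defines a type-level pair, so it may be regarded as an extension of $\NFUm$. Hailperin \cite{hai44} showed that $\NF$ is finitely axiomatisable. We refer to \cite{for95, hol98} for the development of mathematics in these theories.

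We write $V$ for the universal set, $\iota$ for the singleton map and $\mathbb{N}$ for the set of finite cardinals. Induction and recursion are available for stratified conditions, and a parameter may receive different types at different occurrences. `Finite' always has its internal meaning, while `concrete' refers to the metatheory. A \emph{list} is a finite sequence coded by nested pairs, so that it has the same type as its entries. A \emph{tuple} has concrete length. A definable map $F$ \emph{raises types by one} if $\{x\} \mapsto F(x)$ is a set. Images and preimages of sets and relations under such a map are sets.

The operation $T$ is defined on cardinals by $T(|A|) = |\iota``A|$, and similarly on ordinals. It is an automorphism of $\langle \mathbb{N}, +, \cdot \rangle$, so $n$ and $T(n)$ have the same residue modulo any concrete number. A set $A$ is \emph{Cantorian} if $|A| = |\iota``A|$, and \emph{strongly Cantorian} if $\iota \upharpoonright A$ is a set. An ordinal is Cantorian if it is fixed by $T$. We will consider the following axioms, which come from \cite{ros53}, \cite{for77}, \cite{hen73} and \cite{hol01, sol97}.
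\begin{itemize}
\item[] ($\Ax$) $(\forall n \in \mathbb{N})\, n = T(n)$.
\item[] ($\Ax_\leq$) $(\forall n \in \mathbb{N})\, n \leq T(n)$.
\item[] ($\Ax_\geq$) $(\forall n \in \mathbb{N})\, n \geq T(n)$.
\item[] ($\CS$) Every Cantorian set is strongly Cantorian.
\item[] ($\SO$) For each formula $\phi$, stratified or not and with parameters, there is a set $A$ such that a Cantorian ordinal satisfies $\phi$ if and only if it belongs to $A$.
\end{itemize}

\begin{Definitions1}
Let $\mathcal{N} \models \NF$. A \emph{fat set} of $\mathcal{N}$ is a set $X$ with $\mathcal{P}(X) \subseteq X$, equipped with an injection $p: X \times X \longrightarrow X$ in $\mathcal{N}$. The structure $\mathcal{N}_X$ has the members of $X$ as its domain and $p$ as its pair. In it, $\mathcal{S}(y)$ means $y \subseteq X$, and $x \in y$ means $x \in y \subseteq X$.
\end{Definitions1}

\begin{Lemma1} \label{Th:Absolute}
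If $X$ is a fat set of $\mathcal{N} \models \NF$ then $\mathcal{N}_X \models \NFUm$. For subsets of $X$ and relations on $X$, the notions of equinumerosity, finiteness, well-ordering, Cantorian set and strongly Cantorian set have the same meaning in $\mathcal{N}$ and $\mathcal{N}_X$. The two structures have isomorphic higher order arithmetics, and the isomorphism commutes with $T$.
\end{Lemma1}

\begin{proof}
The relativisation of a stratified formula to $\mathcal{N}_X$ is stratified, and the subset of $X$ that it defines belongs to $X$. The sets of $\mathcal{N}_X$ are all the subsets of $X$, its relations are (by way of $p$) all the relations on $X$, and its singletons are the true singletons. Finally, $X$ is infinite, so every finite cardinal of $\mathcal{N}$ is the size of a subset of $X$, and the iterated power sets of any subset of $X$ are contained in $X$.
\end{proof}

\section{A generic structure from the universal tree} \label{Sec:Generic}

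Throughout this section we work in $\NFUm$. Let $r = \langle \emptyset, \emptyset \rangle$.

\begin{Definitions1}
A \emph{tree} is a function $t: V \longrightarrow V$ such that $t(r) = r$ and every object is sent to $r$ by some finite iterate of $t$. We define
$$\mathbf{u}(x) = \begin{cases} \langle t, \{t(c)\} \rangle & \textrm{if } x = \langle t, \{c\} \rangle \textrm{ where } t \textrm{ is a tree and } c \neq r,\\ r & \textrm{otherwise,} \end{cases}$$
and $\gamma(c) = \langle \mathbf{u}, \{c\} \rangle$.
\end{Definitions1}

In this definition $x$ and $t$ are one type above $c$, so $\mathbf{u}$ is a set. The map $\gamma$ is injective and raises types by one. When objects are viewed as points of $\mathbf{u}$ we call them \emph{nodes}, and we call $\mathbf{u}(c)$ the \emph{parent} of $c \neq r$. We write $c \sqsubseteq c'$ if some iterate of $\mathbf{u}$ sends $c'$ to $c$. The \emph{depth} of $c$ is the least $n$ with $\mathbf{u}^n(c) = r$. For concrete $k$ let $r_k = \gamma^k(r)$.

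\begin{Lemma1} \label{Th:Tree}
The function $\mathbf{u}$ is a tree, and $\gamma$ is an isomorphism of $\mathbf{u}$ onto the subtree $\{c \mid r_1 \sqsubseteq c\}$. If $c$ has depth $n$ then $\gamma(c)$ has depth $T(n)+1$. The parent of $r_{k+1}$ is $r_k$.
\end{Lemma1}

\begin{proof}
Let $t$ be a tree. A stratified induction shows that if $t$ takes $c$ to $r$ in exactly $n$ steps, then $\mathbf{u}$ takes $\langle t, \{c\} \rangle$ to $\langle t, \{r\} \rangle$ in $T(n)$ steps, and to $r$ in one more. All other objects, including $r$, are sent directly to $r$. So $\mathbf{u}$ is a tree, and the nodes above $\langle t, \{r\} \rangle$ are exactly the $\langle t, \{c\} \rangle$. Now take $t = \mathbf{u}$.
\end{proof}

We next place a generic structure over this tree. Each element sits at a node. It has finitely many arguments, which sit at or above that node, and it may be adjacent to elements at neighbouring nodes.

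\begin{Definitions1}
Let $W$ be the least set that contains $w = \langle c, s, e, f \rangle$ whenever $c$ is a node, $s$, $e$ and $f$ are lists of members of $W$, and every entry of $s$ has first coordinate $\sqsupseteq c$. We call $w$ a \emph{term}, we write $\nd(w) = c$, and we call the entries of $s$ the \emph{arguments} of $w$. Two terms are \emph{adjacent} if the node of one is the parent of the node of the other, and one of the two terms is an entry in the third coordinate of the other.
\end{Definitions1}

Subterms and height are defined by recursion through all three lists. The list $f$ serves only to produce new terms. A set of terms is \emph{closed} if it contains the arguments of its members. The closure $\cl(\bar{w})$ of a tuple is the union of the closures of its entries, and is finite. An \emph{isomorphism} between finite closed sets is a bijection that preserves nodes, argument lists, adjacency and non-adjacency. We write $\bar{u} \equiv \bar{v}$ if some isomorphism $\cl(\bar{u}) \longrightarrow \cl(\bar{v})$ sends $\bar{u}$ to $\bar{v}$. We call $v$ a \emph{copy of $u$ over} a finite closed set $F$ if some isomorphism $F \cup \cl(u) \longrightarrow F \cup \cl(v)$ fixes $F$ pointwise and sends $u$ to $v$.

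Let $U_k = \{w \in W \mid r_k \sqsubseteq \nd(w)\}$, so that $U_0 = W$. Two properties of these sets will be important:
\begin{equation} \label{Eq:Isolation}
U_k \textrm{ is closed, and every term adjacent to a member of } U_{k+1} \textrm{ lies in } U_k.
\end{equation}
Let $W'$ be the set of terms all of whose subterms lie in $U_1$.

\begin{Lemma1} \label{Th:Extension}
Let $F \subseteq G$ be finite closed sets, let $h: F \longrightarrow F'$ be an isomorphism and let $H$ be a finite set of terms. Then $h$ extends to an isomorphism $G \longrightarrow G'$ such that no member of $G' \setminus F'$ belongs to $H$ or is adjacent to a member of $H \setminus F'$. Moreover, every finite closed subset of $U_1$ is isomorphic to a subset of $W'$.
\end{Lemma1}

\begin{proof}
We add the members of $G \setminus F$ in order of height. Suppose that $h$ has been extended to $K \longrightarrow K'$ and that the next term $w$ has argument list $s$. Let $w' = \langle \nd(w), h(s), e, f \rangle$, where $e$ lists the images of the members of $K$ adjacent to $w$, and $f$ lists $K' \cup H$. Then $w'$ is not a subterm of any member of $K' \cup H$. So it lies outside this set, and is adjacent there to exactly the entries of $e$. Put $h(w) = w'$. If $F = H = \emptyset$ and $G \subseteq U_1$ then all the terms produced lie in $W'$.
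\end{proof}

Define $g(\langle c, s, e, f \rangle) = \langle \gamma(c), g(s), g(e), g(f) \rangle$, where $g$ is applied to lists entry by entry. This is a stratified recursion for the function $\{w\} \mapsto g(w)$, so $g$ raises types by one. By Lemma \ref{Th:Tree}, $g$ is a bijection from $W$ onto $W'$ that preserves arguments, adjacency and non-adjacency, and acts as $\gamma$ on nodes. Hence $\bar{u} \equiv \bar{v}$ if and only if $g(\bar{u}) \equiv g(\bar{v})$.

\begin{Definitions1}
A set $R$ of $n$-tuples of terms is \emph{invariant} if it is closed under $\equiv$. Its \emph{descent} is the set
$$R^{\downarrow} = \{\bar{v} \mid \bar{v} \equiv g(\bar{u}) \textrm{ for some } \bar{u} \in R\}.$$
\end{Definitions1}

\begin{Lemma1} \label{Th:Descent}
\begin{itemize}
\item[(i)] A relation that is first order definable over $W$ from invariant relations, without parameters, is invariant.
\item[(ii)] Descent is a bijection from the invariant relations on $W$ to the invariant relations on $U_1$, and $R(\bar{w})$ holds if and only if $R^\downarrow(g(\bar{w}))$ does.
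\item[(iii)] If a formula defines $R$ over $W$ from invariant relations $R^1, \ldots, R^m$, then it defines $R^\downarrow$ over $U_1$ from their descents. A sentence has the same truth value in the two structures.
\end{itemize}
\end{Lemma1}

\begin{proof}
Invariance is preserved by Boolean operations, and by Lemma \ref{Th:Extension} it is preserved by projection. This gives (i). Every tuple from $U_1$ is equivalent to one of the form $g(\bar{w})$, and $g$ preserves and reflects $\equiv$. So an invariant relation on $U_1$ is determined by its preimage under $g$, which gives (ii) and the Boolean cases of (iii). For projection, suppose that $R^\downarrow(g(\bar{w}), v)$. Then $(g(\bar{w}), v) \equiv (g(\bar{w}'), g(v'))$ for some $(\bar{w}', v') \in R$. Since $\bar{w} \equiv \bar{w}'$, part (i) gives $\exists x R(\bar{w}, x)$. The converse is immediate from (ii).
\end{proof}

By (ii) we have $U_k^\downarrow = U_{k+1}$. Also, the descents of equality, of $\equiv$, of `$\nd(v) = \nd(w)$' and of `$w \in \cl(v)$' are their restrictions to $U_1$. The next lemma says that a member of $U_1$ can be related to a given parameter in at most $|\iota``V|$ ways, however the parameter is chosen.

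\begin{Lemma1} \label{Th:Code}
There is a function $\code: W \times U_1 \longrightarrow \gamma``V$ such that
\begin{itemize}
\item[(i)] if $(p, u) \equiv (p', u')$ then $\code(p, u) = \code(p', u')$,
\item[(ii)] if $\code(p, u) = \code(p, u')$ then $(p, u) \equiv (p, u')$.
\end{itemize}
\end{Lemma1}

\begin{proof}
Let $\ell(w)$ be the list consisting of $w$ followed by the lists $\ell(w')$ for the successive arguments $w'$ of $w$. It enumerates $\cl(w)$, and isomorphisms preserve it. Given $p$ and $u$, record the nodes of the entries of $\ell(u)$. For each position $i$ in $\ell(u)$ and each position $j$ in the concatenation of $\ell(u)$ and $\ell(p)$, record also whether the two entries are equal, whether they are adjacent, and for which $n$ the entry at $j$ is the $n^{\textrm{th}}$ argument of the entry at $i$.

This record is a finite object made of natural numbers and members of $\gamma``V$. The set $\gamma``V$ has more than one member and carries the pairing function $(\gamma(a), \gamma(b)) \mapsto \gamma(\langle a, b \rangle)$, so the record can be coded by one of its members. Call this member $\code(p, u)$. Clause (i) is clear. In (ii), the required isomorphism fixes $\cl(p)$ and sends $\ell(u)$ to $\ell(u')$ entry by entry.
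\end{proof}

\section{Comprehension from the generic structure} \label{Sec:Comprehension}

We continue to work in $\NFUm$. Every set is a node, so a term can carry a set of codes, and can therefore serve as a name for a subset of $U_1$. In the other direction, a term at the root is determined by its neighbours in $U_1$, while its argument can be any term at all. These two facts are expressed by the relations $\varepsilon$ and $\mathsf{L}$ below. The relation $\mathsf{D}$ is needed only in Section \ref{Sec:Cantorian}, and the remaining relations copy the ground model.

\begin{Definitions1} \label{Df:Basic}
For $u, x \in U_1$ and $p, v, w, z \in W$ we define the following \emph{basic relations}.
\begin{itemize}
\item[(i)] $u \eps v$ if $\nd(v) = r$ and the argument list of $v$ is some $(z, p)$ with $\code(p, u) \in \gamma``\nd(z)$.
\item[(ii)] $\mathsf{L}(v, w)$ if there is a term $y$ with node $r$ and argument list $(w)$ such that, for all $u \in U_1$, $u \eps v$ if and only if $u$ is adjacent to $y$.
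\item[(iii)] $\mathsf{D}(u, x, p)$ if $\code(p, u) = \nd(x)$.
\item[(iv)] $u \mem v$ if $\nd(u) \in \gamma``\nd(v)$.
\item[(v)] $v \approx w$ if $\nd(v) = \nd(w)$; $\mathsf{S}(v)$ if $\nd(v)$ is a set; $\mathsf{P}(v, w, z)$ if $\nd(z) = \langle \nd(v), \nd(w) \rangle$.
\end{itemize}
\end{Definitions1}

Each of these definitions has a stratification that gives all the terms the same type, so the basic relations are sets. They are invariant by Lemmas \ref{Th:Descent}(i) and \ref{Th:Code}(i). Let $\mathcal{L}_0$ be the language with equality and a symbol for each basic relation. We call an $\mathcal{L}_0$-formula stratified if its variables can be given types so that the last argument of $\varepsilon$, $\mathsf{D}$ or $\mu$ is one type above the other arguments, and the arguments of each remaining symbol all have the same type. Two objects are \emph{coextensional} if they have the same $\varepsilon$-members.

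\begin{Definitions1}
The $\mathcal{L}_0$-theory $\SF$ has the following axioms, all of which are stratified.
\begin{itemize}
\item[(A1)] $\forall \bar{p} \exists v \forall u (u \eps v \iff \phi(u, \bar{p}))$, for each stratified $\phi$ in which $v$ is not free.
\item[(A2)] For every $w$ there is a $v$ with $\mathsf{L}(v, w)$. If $\mathsf{L}(v, w)$ then $v$ has an $\varepsilon$-member, and for all $v'$ coextensional with $v$ and all $w'$ we have $\mathsf{L}(v', w') \iff w' = w$.
\item[(A3)] There are $v \not\approx v'$ that have no $\varepsilon$-members.
\item[(A4)] The relation $\approx$ is an equivalence relation respected by $\mu$, $\mathsf{S}$ and $\mathsf{P}$. Modulo $\approx$, these satisfy the axioms of $\NFUm$ other than comprehension. For every $v$ there is a $z$ such that $\mathsf{S}(z)$ and $\forall u (u \mem z \iff \exists u' (u' \approx u \land u' \eps v))$.
\item[(A5)] For all $u$ and $p$, the objects $x$ with $\mathsf{D}(u, x, p)$ form a single $\approx$-class.
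\end{itemize}
\end{Definitions1}

Write $R_j$ for the $j$-fold descent of a basic relation $R$. Let $\phi$ be a stratified formula with types in $\{0, \ldots, d\}$ and let $k \geq d$. We obtain $\phi^{[k]}$ by restricting each variable of type $\tau$, free or bound, to $U_{k-\tau}$, and reading $R$ as $R_{k-\tau}$ when its last argument has type $\tau$. By Lemma \ref{Th:Descent}, $\phi^{[k]}$ defines an invariant relation, $\phi^{[k+1]}$ defines the descent of this relation, and
\begin{equation} \label{Eq:Step}
\phi^{[k]}(\bar{w}) \iff \phi^{[k+1]}(g(\bar{w})).
\end{equation}

\begin{Lemma1} \label{Th:Axioms}
If $\sigma$ is an axiom of $\SF$ with types in $\{0, \ldots, d\}$ then $\NFUm$ proves $\sigma^{[d]}$.
\end{Lemma1}

\begin{proof}
We first show that for every concrete $j$ and every invariant $R \subseteq U_{j+1} \times U_j$,
\begin{equation} \label{Eq:Naming}
(\forall p \in U_j)(\exists v \in U_j)(\forall u \in U_{j+1})(u \mathrel{\varepsilon_j} v \iff R(u, p)).
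\end{equation}
By Lemma \ref{Th:Descent}, $R$ is the $j$-fold descent of an invariant subset of $U_1 \times U_0$, and it is enough to treat the case $j = 0$. Given $p$, let $z$ be a term whose node is the set
$$\{c \mid \gamma(c) = \code(p, u) \textrm{ for some } u \textrm{ with } R(u, p)\},$$
and let $v$ be a term with node $r$ and argument list $(z, p)$. By Lemma \ref{Th:Code}(ii), $v$ is as required.

Now consider an instance of (A1), in which $u$ ranges over $U_{j+1}$ and $v$ over $U_j$. Fix $\bar{p}$, let $Z = \{u \mid \phi^{[d]}(u, \bar{p})\}$ and let $F = \cl(\bar{p})$. Let $p$ be a term with node $r_j$ whose arguments enumerate $F \cap U_j$. Suppose that $u, u' \in U_{j+1}$ and $(p, u) \equiv (p, u')$. Then $u'$ is a copy of $u$ over $F \cap U_j$. By (\ref{Eq:Isolation}), no member of $F \setminus U_j$ belongs to or is adjacent to a member of $\cl(u) \cup \cl(u')$. So $u'$ is a copy of $u$ over $F$, and $u \in Z$ if and only if $u' \in Z$. It follows that $Z = \{u \mid R(u, p)\}$, where $R$ is the closure of $Z \times \{p\}$ under $\equiv$. Now apply (\ref{Eq:Naming}).

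By (\ref{Eq:Step}) the other axioms need only be checked with the highest type ranging over $W$. For a term $y$ with node $r$, let $N(y)$ be the set of members of $U_1$ adjacent to $y$. If $y'$ is another such term then $\langle r_1, (), (y), (y') \rangle$ belongs to $N(y) \setminus N(y')$. So $N(y)$ is non-empty and determines $y$. It has a name by (\ref{Eq:Naming}), and every $w \in W$ is the sole argument of some such $y$. This gives (A2). Terms without arguments exist at every node and have no $\varepsilon$-members, which gives (A3). For the last clause of (A4), take $z$ with node $\{c \mid \gamma(c) = \nd(u) \textrm{ for some } u \eps v\}$. The rest of (A4) and (A5) are immediate from the definitions.
\end{proof}

To obtain a one-sorted structure we take the direct limit of
$$U_0 \stackrel{g}{\longrightarrow} U_1 \stackrel{g}{\longrightarrow} U_2 \stackrel{g}{\longrightarrow} \cdots.$$
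The limit over the concrete natural numbers would give a model of $\SF$, but it need not be definable. We therefore index the limit by a definable cut, using Solovay's method of shortening cuts (see \cite{hp93}).

Fix a finite set $\Phi$ of stratified $\mathcal{L}_0$-formulae, with types in $\{0, \ldots, d\}$, that is closed under subformulae and contains a variant of every atomic formula with types in this range. If $G$ is $\gamma$, $g$ or descent, and $n \in \mathbb{N}$, let `$G^n(x) = y$' say that some list of length $n+1$ begins with $x$, ends with $y$, and has each entry after the first equal to the image under $G$ of the one before. This unstratified formula extends the notation $U_n$, $R_n$ and $\phi^{[n]}$ to $n \in \mathbb{N}$. Let $\Theta(n)$ be the conjunction of the following statements.
\begin{itemize}
\item[(a)] $\gamma^n$ and $g^n$ are total injective maps on nodes and terms respectively, and $\nd(g^n(w)) = \gamma^n(\nd(w))$. The sets $U_n$ and $R_n$, for $R$ basic, exist uniquely and are invariant.
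\item[(b)] $U_n$ consists of the terms whose node is in the range of $\gamma^n$, and $\approx_n$ is equality of nodes on $U_n$.
\item[(c)] If $\phi \in \Phi$ and $d \leq k \leq n$ then $\phi^{[k]}(\bar{w}) \iff \phi^{[n]}(g^{n-k}(\bar{w}))$ for all $\bar{w}$.
\item[(d)] If $\mathsf{D}_n(u, x, p)$ and $\mathsf{D}_n(u', x, p)$ then $(p, u) \equiv (p, u')$.
\end{itemize}
Let $I$ be the class of $n \in \mathbb{N}$ such that $\Theta(m)$ holds for all $m \leq n$. We have $0 \in I$, using Lemma \ref{Th:Code}(ii) for (d). Suppose that $n \in I$. Appending or removing the last entry of a list shows that $G^{n+1} = G \circ G^n$, and then each clause of $\Theta(n+1)$ follows from one application of Lemma \ref{Th:Descent}. Thus $I$ is an initial segment of $\mathbb{N}$ closed under successor. Splitting a list shows that $G^{k+m} = G^m \circ G^k$ whenever $k+m \in I$.

\begin{Definitions1}
The domain of the structure $\Delta$ consists of the pairs $(k, w)$ with $k \in I$ and $w \in U_k$, where $(k, w)$ is identified with $(k+m, g^m(w))$ whenever $k+m \in I$. We write $[k, w]$ for the resulting element. We put $[k+1, u] \eps [k, v]$ if and only if $u \mathrel{\varepsilon_k} v$, and similarly for $\mathsf{D}$ and $\mu$. For the remaining symbols, all the arguments are represented at the same $k$.
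\end{Definitions1}

Any tuple from $\Delta$ has representatives of the required form, and (c) shows that their choice does not matter.

\begin{Lemma1} \label{Th:Limit}
Let $\phi \in \Phi$ have free variables of types $\tau_1, \ldots, \tau_n$. If $d \leq k \in I$ and $w_i \in U_{k-\tau_i}$ then
$$\Delta \models \phi([k-\tau_1, w_1], \ldots, [k-\tau_n, w_n]) \textrm{ if and only if } \phi^{[k]}(w_1, \ldots, w_n).$$
In particular, every axiom of $\SF$ that belongs to $\Phi$ holds in $\Delta$. If $\Phi$ contains (A4) then $\langle \Delta/{\approx}, \mu, \mathsf{S}, \mathsf{P} \rangle$ is definably isomorphic to the ground universe.
\end{Lemma1}

\begin{proof}
We use induction on $\phi$. The only case that needs comment is that of $\Delta \models \exists x \psi$. If $[l, w]$ is a witness then all the elements involved are represented at $k' = \max(k, l+d) \in I$. So $(\exists x \psi)^{[k']}(g^{k'-k}(\bar{w}))$ holds, and (c) gives $(\exists x \psi)^{[k]}(\bar{w})$. The statement about axioms now follows from Lemma \ref{Th:Axioms}.

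Let $\nu([k, w])$ be the $c$ with $\gamma^k(c) = \nd(w)$. By (a) and (b), $\nu$ induces a bijection from $\Delta/{\approx}$ onto $V$, and every $\approx$-class contains an element of the form $[0, w]$. For such elements, $[0, u] \mem [0, v]$ if and only if $g(u) \mem v$, that is, if and only if $\nd(u) \in \nd(v)$. The relations $\mathsf{S}$ and $\mathsf{P}$ are preserved by definition.
\end{proof}

\section{Models of $\NF$ from models of $\NFU$} \label{Sec:NF}

Crabb\'{e} \cite{cra92} showed that stratified comprehension alone interprets weak extensionality. The urelements that result can be removed if there are as many sets as objects, a device familiar from the work of Boffa \cite{bof73}. Axiom (A2) supplies the injection that is needed for this.

\begin{Lemma1} \label{Th:Extensional}
There are formulae that define, in every $\Delta \models \SF$, a model $\mathcal{N} \models \NF$, a fat set $X$ of $\mathcal{N}$, and an isomorphism between $\mathcal{N}_X$ and $\langle \Delta/{\approx}, \mu, \mathsf{S}, \mathsf{P} \rangle$.
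\end{Lemma1}

\begin{proof}
Call $v$ a \emph{name} of its extension $\{u \mid u \eps v\}$, and let $\mathcal{V}$ be the collection of all extensions. Formally, $\mathcal{V}$ is $\Delta$ modulo coextensionality. Let $\mathcal{V}_s$ consist of the $b \in \mathcal{V}$ that are closed under coextensionality. We identify $b \in \mathcal{V}_s$ with the collection of those $a \in \mathcal{V}$ whose names lie in $b$, and write $a \in_0 b$ for membership in this collection. By (A1), every subcollection of $\mathcal{V}$ defined by a stratified formula is a member of $\mathcal{V}_s$. Call a partial map on $\mathcal{V}$ \emph{level} if it has a stratified definition in which the names of the argument and the value have the same type.

Let $X \subseteq \mathcal{V}$ be the collection of $\approx$-classes, let $X_s$ be the collection of classes of objects satisfying $\mathsf{S}$, and let $Y \subseteq \mathcal{V}_s$ be the collection of subcollections of $X$. For $z$ with $\mathsf{S}(z)$, let $e$ send the class of $z$ to the collection of the classes of those $u$ with $u \mem z$. If $u$ has type $0$ then $z$ and the names of the class of $u$ have type $1$, and the names of the argument and value of $e$ both have type $2$. So $e$ is level. By (A1) and (A4) it is a bijection from $X_s$ onto $Y$.

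For $b \in \mathcal{V}$ let
$$i(b) = \{v \mid v \textrm{ has no } \varepsilon\textrm{-members, or } \mathsf{L}(v, w) \textrm{ for some } w \in b\}.$$
The map $i$ is level. By (A2) it takes values in $\mathcal{V}_s$, and it is injective because $w \in b$ if and only if $\mathsf{L}(v, w)$ for some $v \in i(b)$. The empty extension is an $\in_0$-member of $i(b)$, so $i(b) \notin Y$. By (A3), $i(b) \notin X$.

Let $C$ be either $\mathcal{V} \setminus X_s$ or $\mathcal{V}_s \setminus Y$. We have shown that $i$ maps $\mathcal{V}$ into $C$. Let $O$ be the intersection of all members of $\mathcal{V}_s$ that include $\mathcal{V} \setminus C$ and are closed under $i$. The map that agrees with $i$ on $O$ and is the identity elsewhere is a level bijection from $\mathcal{V}$ onto $C$. Hence there is a level bijection from $\mathcal{V} \setminus X_s$ onto $\mathcal{V}_s \setminus Y$. Its union with $e$ is a level bijection $\pi: \mathcal{V} \longrightarrow \mathcal{V}_s$.

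Let $\mathcal{N} = \langle \mathcal{V}, \in^* \rangle$, where $a \in^* b$ if and only if $a \in_0 \pi(b)$. Since $\pi$ is injective, $\mathcal{N}$ is extensional. Since $\pi$ is level, a stratified formula about $\mathcal{N}$ translates to a stratified $\mathcal{L}_0$-formula, and so defines some $b \in \mathcal{V}_s$. The set $\pi^{-1}(b)$ witnesses comprehension. Thus $\mathcal{N} \models \NF$. In the same way, $X$ and the pairing function that $\mathsf{P}$ induces on it are sets of $\mathcal{N}$. The subsets of $X$ in $\mathcal{N}$ are the members of $\pi^{-1}``Y = X_s$, so $X$ is fat. Finally, $\pi$ extends $e$, so membership in $\mathcal{N}_X$ is given by $\mu$.
\end{proof}

We can now answer the first part of Question \ref{Q:Main}.

\begin{Theorems1} \label{Th:Main}
There is an interpretation of $\NF$ in $\NFUm$ with the following property. If $\mathcal{M} \models \NFUm$ and $\mathcal{M}^*$ is the model of $\NF$ that it interprets, then there is a fat set $X$ of $\mathcal{M}^*$ and an isomorphism $\mathcal{M} \cong \mathcal{M}^*_X$ that is definable in $\mathcal{M}$.
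\end{Theorems1}

\begin{proof}
Since $\NF$ is finitely axiomatisable, the conclusion of Lemma \ref{Th:Extensional} is expressed by a single $\mathcal{L}_0$-sentence. By compactness it follows from finitely many axioms of $\SF$. Choose $\Phi$ to contain these axioms and (A4), and apply Lemma \ref{Th:Limit}. None of the definitions involved depends on $\mathcal{M}$ or uses parameters.
\end{proof}

Together with Lemma \ref{Th:Absolute} this gives:

\begin{Coroll1}
Up to isomorphism, the models of $\NFUm$ are exactly the fat sets in models of $\NF$, and the models of $\NFU$ are exactly the well-orderable fat sets in models of $\NF$. \hfill$\Box$
\end{Coroll1}

\section{The Cantorian sets of the interpretation} \label{Sec:Cantorian}

To transfer $\CS$ we must show that the interpretation adds no new Cantorian cardinalities. The idea is that a set which depends on generic terms depends on terms of some least depth, and that passing to the set of singletons changes this depth. We return to working in $\NFUm$.

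\begin{Lemma1} \label{Th:Support}
Let $R$ and $B$ be invariant relations and let $p, \bar{q}$ be terms. Suppose that $R(\cdot, \cdot, p)$ is a partial equivalence relation $\sim$, so that $R^\downarrow(\cdot, \cdot, g(p))$ is a partial equivalence relation $\sim'$. Suppose that there is a bijection from the $\sim$-classes to the $\sim'$-classes such that $B(u, u', \bar{q})$ holds exactly when the class of $u$ is sent to the class of $u'$. If $u \sim u$ and $(p, u) \equiv (p, u')$ then $u \sim u'$.
\end{Lemma1}

\begin{proof}
Let $F = \cl(p, g(p), \bar{q})$. For $u \sim u$ let $\supp(u) = \bigcap \{\cl(v) \mid v \sim u\}$, and let $K$ be the union of these sets. Define $\supp'$ and $K'$ in the same way from $\sim'$. By Lemma \ref{Th:Descent} there is an invariant $Q$ with $K = \{w \mid Q(w, p)\}$ and $K' = \{w \mid Q^\downarrow(w, g(p))\}$.

\textbf{Claim 1:} $K \setminus F = K' \setminus F$.

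Let $w \in \supp'(u') \setminus F$, choose $u$ with $B(u, u', \bar{q})$, and let $v \sim u$. Suppose that $w \notin \cl(v)$. By Lemma \ref{Th:Extension} there is a copy $u''$ of $u'$ over $F \cup \cl(v)$ with $w \notin \cl(u'')$. From $B(v, u', \bar{q})$ we get $B(v, u'', \bar{q})$, so $u'' \sim' u'$. This contradicts $w \in \supp'(u')$. Hence $w \in \supp(u)$. The other inclusion is proved symmetrically.

\textbf{Claim 2:} $K \subseteq \cl(p)$.

Let $N$ be the set of nodes of members of $K \setminus \cl(p)$, and let $N'$ be the set of nodes of members of $K' \setminus \cl(g(p))$. Every member of $K \setminus \cl(p)$ has a copy over $\cl(p)$ outside $F$, and this copy lies in $K$. So $N$ is the set of nodes of members of $K \setminus F$. The same holds for $N'$ and $K'$, so $N = N'$ by Claim 1. On the other hand $N' = \gamma``N$. Indeed, $g$ maps $K \setminus \cl(p)$ into $K' \setminus \cl(g(p))$, and by Lemma \ref{Th:Extension} every $w' \in K'$ satisfies $(w', g(p)) \equiv (g(w), g(p))$ for some $w \in K$. If $N$ were non-empty then the least depth $n$ of a member of $N$ would satisfy $n = T(n)+1$, by Lemma \ref{Th:Tree}. This is impossible because $T$ preserves parity.

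\textbf{Claim 3:} If $u \sim u$ then there is a $v \sim u$ with $\cl(v) \cap \cl(u) \subseteq \cl(p)$.

Choose $v \sim u$ with $E = (\cl(v) \cap \cl(u)) \setminus \cl(p)$ as small as possible, and suppose that $w \in E$. By Claim 2 there is a $v' \sim u$ with $w \notin \cl(v')$. Take a copy $v''$ of $v$ over $\cl(p, v')$ such that $\cl(v'')$ meets $\cl(u)$ only inside $\cl(p, v')$. Then $v'' \sim v' \sim u$, and $\cl(v'')$ has the same intersection with $\cl(p, v')$ as $\cl(v)$ has. So $(\cl(v'') \cap \cl(u)) \setminus \cl(p)$ is contained in $E \cap \cl(v')$, contradicting the choice of $v$.

Now fix $u \sim u$. Call a pair $u_1, u_2$ of copies of $u$ over $\cl(p)$ \emph{free} if $\cl(u_1) \setminus \cl(p)$ and $\cl(u_2) \setminus \cl(p)$ are disjoint and have no adjacencies between them. Any two free pairs are isomorphic over $\cl(p)$. Take $v$ as in Claim 3, and let $u_1$ be the copy of $u$ over $\cl(p, v)$ given by Lemma \ref{Th:Extension} with $H = \cl(u)$. Then $u_1 \sim v \sim u$, and the choice of $v$ ensures that the pair $u, u_1$ is free. So every free pair is related by $\sim$. Given any copy $u'$ of $u$ over $\cl(p)$, Lemma \ref{Th:Extension} provides a third copy that forms a free pair with each of $u$ and $u'$. Therefore $u \sim u'$.
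\end{proof}

\begin{Theorems1} \label{Th:Cantorian}
The interpretation in Theorem \ref{Th:Main} can be chosen so that, in addition, every Cantorian set of $\mathcal{M}^*$ is equinumerous in $\mathcal{M}^*$ with a subset of $X$.
\end{Theorems1}

\begin{proof}
Consider the following stratified $\mathcal{L}_0$-formulae, which refer to the model $\mathcal{N}$ of Lemma \ref{Th:Extensional} by way of names.
\begin{itemize}
\item $\psi(u, u', z)$ says that $u$ and $u'$ name one and the same member of the set named by $z$. Here $z$ is one type above $u$ and $u'$.
\item $\chi(u, u', f)$ says that the function named by $f$ sends the object named by $u$ to the singleton of the object named by $u'$. Here $u$ is one type above $u'$.
\item $\beta(z, z', f)$ says that $\psi(\cdot, \cdot, z)$ and $\psi(\cdot, \cdot, z')$ are partial equivalence relations and that $\chi(\cdot, \cdot, f)$ induces a bijection between their classes, in the sense of Lemma \ref{Th:Support}. Here $z$ is one type above $z'$.
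\item $\theta(z)$ says that $\psi(u, u, z)$, $\mathsf{D}(u, x, z)$ and $\mathsf{D}(u', x, z)$ together imply $\psi(u, u', z)$. We give $z$ the same type $\tau$ as in $\beta$.
\end{itemize}
Let $z$ name the set $Z$ of $\mathcal{N}$. The theory $\SF$ proves that if $Z$ is Cantorian then $\beta(z, z, f)$ holds for some $f$. It also proves that if $\theta(z)$ holds then $\iota``\iota``Z$ injects into $X$. To see this, for $a \in Z$ let $J(a)$ be the set of $\approx$-classes of those $x$ such that $\mathsf{D}(u, x, z)$ for some name $u$ of $a$. By (A5) and $\theta(z)$, the sets $J(a)$ are non-empty and pairwise disjoint. The definition is stratified with $J(a)$ two types above $a$. So $\{\{a\}\} \mapsto J(a)$ is a set of $\mathcal{N}$, and is an injection into $\mathcal{P}(X) \subseteq X$.

Enlarge $\Phi$ to contain $\beta$, $\theta$ and the finitely many axioms used in these two proofs. A Cantorian set $Z$ is equinumerous with $\iota``\iota``Z$, so it remains to show that $\beta(z, z, f)$ implies $\theta(z)$ in $\Delta$.

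Take $k \in I$ large enough, put $j = k - \tau$, and write $z = [j, p] = [j+1, g(p)]$. By Lemma \ref{Th:Limit}, $\beta^{[k]}(p, g(p), q)$ holds for a representative $q$ of $f$. In $\beta^{[k]}$, the occurrences of $\psi$ with parameter $z$ define an invariant relation $R$. The occurrences with parameter $z'$ are one type lower, and so define $R^\downarrow$. Thus Lemma \ref{Th:Support} applies. Together with clause (d) of $\Theta(j)$ it gives $\theta^{[k]}(p)$. By Lemma \ref{Th:Limit} again, $\Delta \models \theta(z)$.
\end{proof}

\section{The strength of extensions of $\NF$} \label{Sec:Strength}

We now turn to the second part of Question \ref{Q:Main}. Call an object \emph{well-founded} if it belongs to every set $Z$ with $\mathcal{P}(Z) \subseteq Z$.

\begin{Theorems1} \label{Th:Conservative}
The theories $\NF$ and $\NFUm$ prove the same sentences of higher order arithmetic with a symbol for $T$, and the same $\in$-sentences relativised to the well-founded sets.
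\end{Theorems1}

\begin{proof}
Since $\NF$ extends $\NFUm$, it is enough to show that $\mathcal{M}^*$ and $\mathcal{M}^*_X$ agree on these sentences. For arithmetic this is Lemma \ref{Th:Absolute}. The sets $Z$ with $\mathcal{P}(Z) \subseteq Z$ are closed under intersection and include $X$, so only subsets of $X$ need be considered in the definition of well-foundedness. For these the condition has the same meaning in both structures. Since $\mathcal{P}(X)$ is one of them, every well-founded object is a subset of $X$, and the two membership relations agree.
\end{proof}

\begin{Theorems1} \label{Th:Mutual}
Let $A$ be one of $\Ax$, $\Ax_\leq$, $\Ax_\geq$, $\CS$ and $\CS + \SO$. Then $\NF + A$ and $\NFUm + A$ are mutually interpretable.
\end{Theorems1}

\begin{proof}
Let $\mathcal{M} \models \NFUm + A$, and take $\mathcal{M}^*$ as in Theorem \ref{Th:Cantorian}. We show that $\mathcal{M}^* \models A$. For the counting axioms this is Lemma \ref{Th:Absolute}. A Cantorian set of $\mathcal{M}^*$ is equinumerous with a subset of $X$, and this subset is Cantorian in $\mathcal{M}$. If $\mathcal{M} \models \CS$ then it is strongly Cantorian in $\mathcal{M}$, and hence in $\mathcal{M}^*$. Being strongly Cantorian is preserved by bijections, so $\mathcal{M}^* \models \CS$.

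The ordinals of $\mathcal{M}$ correspond to the order types in $\mathcal{M}^*$ of well-orderings of subsets of $X$. This correspondence is definable in $\mathcal{M}$, commutes with $T$ and carries sets to sets. By Theorem \ref{Th:Cantorian} its range includes all the Cantorian ordinals of $\mathcal{M}^*$. So a definable class of Cantorian ordinals of $\mathcal{M}^*$ corresponds to one of $\mathcal{M}$, and $\SO$ passes from $\mathcal{M}$ to $\mathcal{M}^*$.
\end{proof}

The results in the literature are mostly stated for $\NFU$, so we need to restore Choice. The following lemma is a routine combination of constructibility with the model construction of \cite{bof88} (see also \cite{sol97}).

\begin{Lemma1} \label{Th:Choice}
There is an interpretation of $\NFU$ in $\NFUm$ that preserves first order arithmetic, each of the three counting axioms, and $\CS$.
\end{Lemma1}

\begin{proof}
G\"{o}del's hierarchy can be built in type theory along any well-ordering, as a well-founded extensional relation (see \cite{mat01}). Build it along the set of all ordinals. Then $T$ extends to an isomorphism from each $L_\alpha$ onto $L_{T(\alpha)}$. Let $\kappa_0$ be the order type of the set of all ordinals and let $\kappa_i = T^i(\kappa_0)$. These form a strictly decreasing sequence of uncountable initial ordinals. By condensation, every subset of $L_{\kappa_{i+1}}$ in the hierarchy belongs to $L_{\kappa_i}$.

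The new universe is $L_{\kappa_0}$, with the Kuratowski pair of $L$. Its sets are the $y \subseteq L_{\kappa_1}$, and $x$ is a member of such a $y$ if $T(x) \in y$. Given a stratified formula with types at most $d$, replace each variable $y$ of type $\tau$ by $T^{d-\tau}(y) \in L_{\kappa_{d-\tau}}$. The result is a formula over $L_{\kappa_0}$ with parameters. For a variable of type $\tau < d$ it defines a subset of $L_{\kappa_{d-\tau}}$, which lies in $L_{\kappa_{d-\tau-1}}$. The preimage of this subset under $T^{d-\tau-1}$ witnesses comprehension. The canonical well-ordering of $L_{\kappa_1}$ witnesses Choice.

The new well-orderings are the constructible well-orderings of subsets of $L_{\kappa_1}$, and the singleton image of such an $R$ is isomorphic to $T(R)$. So the new ordinals form an infinite initial segment of the old ones, with the same $T$ operation. This deals with arithmetic and the counting axioms. The axiom $\CS$ implies that every ordinal below a Cantorian ordinal is Cantorian. That statement passes to the interpretation, and with Choice it implies $\CS$.
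\end{proof}

Solovay proved that $\NFU + \CS$ is equiconsistent with $\mathrm{ZFC}$ plus the scheme that asserts, for each concrete $n$, the existence of an $n$-Mahlo cardinal (see \cite{sol97} and \cite{ena04}). He also proved in \cite{sol97} that $\NFU + \CS + \SO$ is equiconsistent with $\mathrm{ZFC}^-$ plus a weakly compact cardinal, where $\mathrm{ZFC}^-$ omits the power set axiom. Theorem \ref{Th:Mutual} and Lemma \ref{Th:Choice} now yield:

\begin{Theorems1} \label{Th:Equiconsistency}
\begin{itemize}
\item[(i)] If $A$ is one of $\Ax$, $\Ax_\leq$, $\Ax_\geq$ and $\CS$, then $\NF + A$ and $\NFU + A$ are mutually interpretable.
\item[(ii)] $\NF + \CS$ is equiconsistent with $\mathrm{ZFC} + \{\textrm{there is an } n\textrm{-Mahlo cardinal} \mid n \in \omega\}$.
\item[(iii)] $\NF + \CS + \SO$ is consistent if $\mathrm{ZFC}^-$ plus a weakly compact cardinal is. \hfill$\Box$
\end{itemize}
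\end{Theorems1}

We can also separate the counting axioms over $\NF$.

\begin{Theorems1} \label{Th:Separation}
\begin{itemize}
\item[(i)] $\NF + \Ax \vdash \Con(\NF + \Ax_\leq)$.
\item[(ii)] $\NF + \Ax_\leq \vdash \Con(\NF + \Ax_\geq)$.
\item[(iii)] $\NF + \Ax_\geq \vdash \Con(\NF)$.
\end{itemize}
\end{Theorems1}

\begin{proof}
McKenzie proves (i) and (ii) with $\NFU$ in place of $\NF$ in \cite{mck15}, and (iii) with $\NFUm$ in place of $\NF$ in \cite{mck16}. By Lemma \ref{Th:Choice}, if $A$ is a counting axiom then every arithmetical theorem of $\NFU + A$ is a theorem of $\NF + A$. So the theories on the left prove $\Con(\NFU + \Ax_\leq)$, $\Con(\NFU + \Ax_\geq)$ and $\Con(\NFUm)$ respectively. Each theory on the right is finitely axiomatisable and interpretable in the corresponding one of these three theories, so the relative consistency statement is provable in Peano arithmetic.
\end{proof}

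By the Second Incompleteness Theorem, $\NF + \Ax_\leq$ does not prove $\Ax$ and $\NF + \Ax_\geq$ does not prove $\Ax_\leq$, provided that these theories are consistent.

Lemma \ref{Th:Choice} says nothing about $\SO$, which leaves the following open:

\begin{Quest1}
Does the converse of Theorem \ref{Th:Equiconsistency}(iii) hold?
\end{Quest1}

\section{The failure of choice in $\NF$} \label{Sec:Choice}

Holmes and Wilshaw \cite{hw} ask which features of their models are forced by the axioms of $\NF$. In our construction the relation $\mathsf{L}$ maps the subsets of $U_1$ onto all of $W$, so that the universe acquires very large quotients. We show that every model of $\NF$ has a well-orderable quotient that is larger than any of its well-orderable subsets. The proof ends with a residue argument of the kind introduced by Specker \cite{spe53}.

We use type-level cardinal exponentiation, for which $2^{T(|A|)} = |\mathcal{P}(A)|$. Let $\mathfrak{m}_k = T^k(|V|)$. In $\NF$ we have $2^{\mathfrak{m}_{k+1}} = \mathfrak{m}_k = \mathfrak{m}_k^2$. For an ordinal $\alpha$, let $|\alpha|$ be the size of the field of a well-ordering of type $\alpha$. The Hartogs number $\aleph(\mathfrak{m})$ is the least $\alpha$ with $|\alpha| \not\leq \mathfrak{m}$. It exists when $\mathfrak{m} \leq \mathfrak{m}_2$, and Hartogs's argument bounds its size by the third iterated exponential of $\mathfrak{m}$ whenever that is defined.

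\begin{Theorems1} \label{Th:Partition}
$\NF$ proves that there is a well-orderable partition of $V$ that does not inject into $\iota``V$.
\end{Theorems1}

\begin{proof}
Suppose not. Then every well-orderable surjective image of a set of size $\mathfrak{m}_1$ has size at most $\mathfrak{m}_1$. Applying $T$, the same holds for $\mathfrak{m}_8$. Let $\eta = \aleph(\mathfrak{m}_7)$, so that $T(\eta) = \aleph(\mathfrak{m}_8) \leq \eta$ and $|\eta| \leq \mathfrak{m}_4$. Let $G(\alpha) = \aleph(2^{2^{|\alpha|}})$ where this exists. The function $G$ is defined for all $\alpha \leq \eta$, is monotone, commutes with $T$, and satisfies $G(\alpha) > \alpha$.

\textbf{Claim:} $\eta \leq G(T(\eta))$.

The argument is one of simple type theory, and we suppress the singleton operations that adjust types. Let $\alpha < \eta$. Since $|\alpha| \leq 2^{\mathfrak{m}_8}$, there are distinct subsets $Z_\xi$, for $\xi < \alpha$, of a set $A$ of size $\mathfrak{m}_8$. Let $D$ be the set of those $\xi$ which, for some $a, b \in A$, are least such that $Z_\xi$ contains exactly one of $a$ and $b$. Then $D$ is well-ordered and is the image of a subset of $A \times A$. By our assumption, its order type $\delta$ is less than $T(\eta)$. For $a \in A$ let $s(a) = \{\xi \in D \mid a \in Z_\xi\}$. If $s(a) = s(b)$ then no $Z_\xi$ separates $a$ from $b$. So $\xi \mapsto s``Z_\xi$ is an injection into $\mathcal{P}(\mathcal{P}(D))$. Hence $\alpha < G(\delta) \leq G(T(\eta))$, which proves the claim.

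Define $f(0) = 0$ and $f(\xi+1) = G(f(\xi))$, taking suprema at limits, for as long as the values exist. Then $f$ is strictly increasing and commutes with $T$. Let $\xi$ be greatest with $f(\xi) \leq \eta$. Then $f(\xi+1)$ exists and exceeds $\eta$, so
$$f(T(\xi)) \leq T(\eta) < f(T(\xi)+1).$$
Since $T(\eta) \leq \eta$ we have $T(\xi) \leq \xi$. If $T(\xi)+3 \leq \xi$ then
$$\eta \leq G(T(\eta)) \leq f(T(\xi)+2) < f(\xi) \leq \eta,$$
which is absurd. So $\xi = T(\xi)+i$ for some $i < 3$. The finite parts of $\xi$ and $T(\xi)$ have the same residue modulo $3$, so $i = 0$. Therefore $f(\xi+1)$ is fixed by $T$, and $|f(\xi+1)| = T^7(|f(\xi+1)|) \leq \mathfrak{m}_7$. This contradicts $f(\xi+1) > \eta$.
\end{proof}

The Partition Principle asserts that every partition of a set $A$ injects into $\iota``A$, and a choice function for a partition is such an injection. We therefore obtain:

\begin{Coroll1}
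$\NF$ refutes the Partition Principle and the Axiom of Choice for well-ordered families of non-empty sets. \hfill$\Box$
\end{Coroll1}

It is shown in \cite{mck15} that $\NFU + \Ax_\geq$ has a model with only finitely many infinite cardinals. Our interpretation adds cardinals outside $X$, so this result does not transfer, and we are left with:

\begin{Quest1}
Does $\NF$ prove that there are infinitely many infinite cardinals?
\end{Quest1}

\end{document}
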